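\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\setlist[enumerate]{label=\normalfont{(\arabic*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Low}{\mathbb{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\qm}{\mathord{?}}
\newcommand{\hqm}{\widehat{\qm}}
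\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Punctured torus slices and the cauliflower]{On quasiconformal equivalence of punctured torus slices and the cauliflower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the quasiconformal type of the Bers and Maskit slices of the once-punctured torus.
Every Bers slice is the image of the cauliflower, the parabolic basin of $z^2+1/4$, under a quasiconformal homeomorphism of the plane.
The same holds for the Maskit slice in its plumbing coordinate, where the homeomorphism converts end invariants into external angles by Minkowski's question mark function.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Conformal dynamics produces fractals both in the dynamical plane and in parameter space.
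Many Julia sets and limit sets have now been classified up to quasiconformal homeomorphisms, while much less is known about parameter spaces.
The basic examples for Kleinian groups are the Bers slices of the once-punctured torus.
They are Jordan domains \cite{Min99}, they are quasiconformally equivalent to one another, and they are not quasidisks \cite{Miy03}.
These results leave the following question open.

\begin{question}\label{q:main}
What is the quasiconformal type of the Bers slice of the once-punctured torus?
\end{question}

The answer turns out to be a Julia set.
By the {\em cauliflower} we mean the bounded Fatou component of $z^2+1/4$.

\begin{theorem}\label{thm:A}
Every Bers slice of the once-punctured torus is the image of the cauliflower under a quasiconformal homeomorphism of $\C$.
\end{theorem}

\begin{remark}
In particular, the Bers boundary is the Julia set of a uniformly quasiregular map of degree $2$.
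The four-punctured sphere has the same Bers slices, since both surfaces cover the orbifold of signature $(2,2,2,\infty)$, so the theorem applies to it as well.
\end{remark}

We deduce Theorem \ref{thm:A} from the case of the {\em Maskit slice} $\cM\subseteq\Hyp$, which lies in the parameter plane of the groups $\langle z+2,\ \mu+1/z\rangle$.
The end invariant parametrizes its closure by a homeomorphism $\Phi:\Hyp\cup\R\longrightarrow\overline\cM$ that is conformal on $\Hyp$ and satisfies $\Phi(\tau+1)=\Phi(\tau)+2$.
In the plumbing coordinate $e^{\pi i\mu}$, the slice becomes a Jordan domain $\cM^*=\exp(\pi i\cM)\cup\{0\}$.

Minkowski's {\em question mark function} $\qm$ is the homeomorphism of $\R$ that fixes the integers and sends the mediant of two Farey neighbors to the midpoint of their images.

\begin{theorem}\label{thm:B}
There is a quasiconformal homeomorphism of $\C$ that maps $\cM^*$ onto the cauliflower and, for each $\xi\in\R$, sends the group with end invariant $\xi$ to the landing point of the external ray of angle $\qm(\xi)$.
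\end{theorem}

\subsection{Historical background}
Keen and Series \cite{KS93} described the interior of $\cM$ by means of pleating rays.
Minsky's classification of punctured torus groups \cite{Min99} settled the topology of the Bers and Maskit slices.
Miyachi \cite{Miy03} then showed that their boundaries have an inward-pointing cusp at every rational end invariant, and Goodman \cite{Goo06} found points at which they spiral infinitely.
McMullen \cite{McM96} conjectured that the Bers boundary is self-similar at fixed points of pseudo-Anosov maps; see \cite{KSWY06} for pictures.
These finer statements concern one boundary point at a time.
Question \ref{q:main} requires estimates that are uniform over all points and all scales.

In the dynamical plane, McMullen \cite{McM25} showed that many Jordan curves with cusps are quasiconformally equivalent to $J(z^2+1/4)$, and related this class to the conformal welding of $\qm$.
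Further universality theorems were obtained for the fat Basilica by Luo, Mj and Mukherjee \cite{LMM26}, and for carpet-free limit sets by Ha\"issinsky and Luo \cite{HL26}.
It is conjectured in \cite{LMM26} that universality reaches parameter space: the main molecule of the family $z^2+cz$ should be quasiconformally equivalent to the fat Basilica.
Our theorems give a Kleinian counterpart of that prediction.

\subsection{Strategy and techniques}
Let $\cE=\C-\overline\cM$, and let $\Psi$ be a conformal map from the lower half-plane $\Low$ onto $\cE$ with $\Psi(z+1)=\Psi(z)+2$.
The {\em welding homeomorphism} of $\cM$ is $h=\Psi^{-1}\circ\Phi:\R\longrightarrow\R$.
Since $J(z^2+1/4)$ is removable, Theorem \ref{thm:B} reduces to the following statement.

\begin{theorem}\label{thm:C}
The homeomorphism $h\circ\qm^{-1}$ is quasisymmetric.
\end{theorem}

This is an assertion about harmonic measure in $\cE$, where the groups are typically not discrete.
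Minsky's theorems control the traces of the discrete groups.
By themselves, they do not prevent the parameter plane from folding, or distant parts of the boundary from nearly touching.

To rule this out, we study the parameters for which the ratios of neighboring traces along a path in the Farey tree lie in the first quadrant.
On this set a Hermitian form in the derivatives of the traces increases along the path.
As a result, each piece of $\partial\cM$ has a conformal chart of definite size that reaches into $\cE$ (Theorem \ref{thm:chart}).
In these charts, Theorem \ref{thm:C} follows from extremal length estimates.
After the two ends of the manifold are exchanged, the same charts form a holomorphic motion that connects the Maskit slice to the Bers slices.

\subsection{Notes and discussions}
We use Bowditch's language of Markoff maps \cite{Bow98}.
Our positivity condition says that the tetrahedra of a layered ideal triangulation are positively oriented.
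For discrete punctured torus groups such positivity is due to Gu\'eritaud \cite{Gue09}, as is the idea of locating flat tetrahedra by their effect on their neighbors.
The Hermitian form is a version of the one used by Neumann and Zagier \cite{NZ85} and by Choi \cite{Cho04} for gluing equations.
We prove what we need directly from the trace relations.

Our argument uses compactness and gives no explicit bound on the dilatation.
We do not treat the Riley slice or slices of higher dimension.

\subsection{Structure of the paper}
Notation and known results are collected in \S\ref{sec:pt}.
The charts are constructed in \S\ref{sec:chart} and are used in \S\ref{sec:weld} to prove Theorem \ref{thm:C}.
Theorems \ref{thm:B} and \ref{thm:A} are proved in \S\ref{sec:qc}.

\section{Punctured torus groups and their traces}\label{sec:pt}
This section fixes notation and states the results of Minsky and of Keen and Series on which we rely.
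Simple closed curves on the once-punctured torus are labeled by their slopes in $\Q\cup\{\infty\}$.

\subsection{Farey intervals}
The {\em Farey intervals} are obtained from $(0,\infty)=(\frac01,\frac10)$ by repeatedly cutting an interval $(r,s)$ at its mediant $r\oplus s$ into two {\em children}.
Each rational $v>0$ is the mediant of exactly one Farey interval $I_v=(r,s)$.
We put
$$
v_0^-=r,\qquad v_0^+=s,\qquad v_{n+1}^\pm=v_n^\pm\oplus v,\qquad v^\pm=v_1^\pm .
$$
The Farey intervals $(v_n^-,v_{n+1}^-)$ and $(v_{n+1}^+,v_n^+)$, $n\geq0$, are the {\em left} and {\em right cells} of $v$.
Their closures cover $I_v-\{v\}$.

We call $p$ an {\em ancestor} of $v$ if $I_v\subsetneq I_p$.
The {\em cell of $p$ at $v$} is then $(v^-,v)$ if $p=r$, it is $(v,v^+)$ if $p=s$, and otherwise it is the cell of $p$ that contains $I_v$.
In each case it is a cell of $p$, and it is a left cell exactly when $v<p$.

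Let $g_v\in\PSL_2(\Z)$ send $(r,v,s)$ to $(0,1,\infty)$.
Then $g_v([v^-,v^+])=[\frac12,2]$ and $g_v(\infty)\in[-\infty,0]$.
We also set $\eta(x)=x/(1-x)$ and $\eta_v=\eta\circ g_v$, so that
\begin{equation}\label{eq:eta}
\eta_v(v)=\infty,\quad \eta_v(v_n^-)=n,\quad \eta_v(v_n^+)=-n-1,\quad \eta_v(\infty)\in[-1,0].
\end{equation}

\subsection{Markoff maps and end invariants}
A {\em Markoff map} assigns a number $t_p\in\C$ to each slope $p$ so that
\begin{equation}\label{eq:markoff}
t_v+t_w=t_rt_s,\qquad t_vt_w=t_r^2+t_s^2
\end{equation}
whenever $r,s$ are Farey neighbors with common neighbors $v,w$.
All of its values are polynomials in the values on any one Farey triangle.
Using $(t_0,t_1,t_\infty)$, we identify the non-zero Markoff maps with the smooth surface
$$
\cX=\{(x,y,z)\in\C^3-\{0\}: x^2+y^2+z^2=xyz\}.
$$
Even sign changes act freely on $\cX$.
The quotient $\cX/\pm$ is the space of conjugacy classes of irreducible representations of the punctured torus group in $\PSL_2(\C)$ with parabolic commutator, and $t_p$ is the trace of the curve $p$ \cite{Bow98}.

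\begin{theorem}[{\cite[Theorem A and \S12]{Min99}}]\label{thm:ELT}
Let $\Delta$ be the diagonal of $\hat\R\times\hat\R$.
Each $(\sigma,\tau)\in(\overline\Low\times\overline\Hyp)-\Delta$ is the pair of end invariants of a unique discrete and faithful representation $Q(\sigma,\tau)\in\cX/\pm$.
The map $Q$ is injective and continuous.
\end{theorem}

The map $Q$ is $\PSL_2(\Z)$-equivariant, and complex conjugation exchanges the ends: $\overline{Q(\sigma,\tau)}=Q(\bar\tau,\bar\sigma)$.
If $p\neq\sigma,\tau$, then $p$ is loxodromic in $Q(\sigma,\tau)$.
Let $\lambda_p$ be its complex length, with $\Re\lambda_p>0$ and $\Im\lambda_p\in(-\pi,\pi]$, and let $\omega_p=2\pi i/\lambda_p\in\Hyp$.
Thus $t_p=\pm2\cos(\pi/\omega_p)$.
We use the following form of the Pivot Theorem.

\begin{theorem}[{\cite[Theorem 4.1]{Min99}}]\label{thm:pivot}
There is a universal constant $R_0$ with the following property.
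Let $p\neq\sigma,\tau$, and let $g\in\PSL_2(\Z)$ send $p$ to $\infty$.
If $|\omega_p|\geq R_0$ or $|g(\tau)-g(\sigma)|\geq R_0$, then the hyperbolic distance between $\omega_p$ and $g(\tau)-g(\sigma)+i$ is at most $R_0$.
\end{theorem}

We say that a Markoff map has {\em real type} if the squares of its values on some Farey triangle are all real.

\begin{lem}\label{lem:real}
Suppose that $\sigma=\infty$ or that $\sigma,\tau\in\hat\R$.
Then a Markoff map of $Q(\sigma,\tau)$ has no zeros and does not have real type.
\end{lem}
\begin{proof}
There are no zeros because the group is torsion-free.
If $x^2,y^2,z^2$ are real, then so is $xyz$.
The subgroup generated by squares then has real traces \cite[\S3.5]{MR03}, so the limit set lies in a circle.
But the domain of discontinuity is either empty or has infinitely many components.
\end{proof}

\subsection{The Maskit slice}
To $\mu\in\C$ we associate the Markoff map with
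$$
t_\infty=2,\qquad t_n=-i(\mu-2n)\quad(n\in\Z).
$$
For $\mu=\Phi(\tau)$ it represents $Q(\infty,\tau)$; that $\Phi$ is a homeomorphism onto $\overline\cM$ is part of \cite[Theorem B]{Min99}.
If $p$ has denominator $q$, induction on \eqref{eq:markoff} gives
\begin{equation}\label{eq:top}
t_p(\mu)=\big(-i(\mu-2p)\big)^q\big(1+O(\mu^{-2})\big)\qquad(\mu\to\infty).
\end{equation}
By \cite{KS93}, the {\em pleating ray} of $u\in\Q$ is an arc in $\cM$ on which $t_u>2$.
One end is asymptotic to the line $\Re\mu=2u$, and the other is the point $\Phi(u)$, where $t_u=2$.

For $I_v=(r,s)$, let $T_v=(t_r,t_v,t_s):\C\longrightarrow\cX$.
This is a proper embedding, as $\mu$ is a polynomial in $T_v(\mu)$.
By equivariance,
\begin{equation}\label{eq:renorm}
T_v(\Phi(\tau))\ \text{ represents }\ Q(g_v(\infty),g_v(\tau)).
\end{equation}

\section{Uniform charts along the boundary}\label{sec:chart}
The goal of this section is to show that traces give coordinates of definite size on both sides of $\partial\cM$.

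\begin{theorem}\label{thm:chart}
There are a compact set $\cK'\subseteq\cX$ and constants $\epsilon_0,\epsilon_1\in(0,1)$ with the following property.
Let $v>1$ be rational, $I_v=(r,s)$, and $\xi\in[v^-,v^+]$.
Then there is a conformal embedding $\psi:\D\longrightarrow\C$ with $\psi(0)=\Phi(\xi)$ so that
\begin{enumerate}
\item $T_v(\psi(\D))\subseteq\cK'$, and $(t_v/t_r)(\psi(z))=e^{\epsilon_0z}\,(t_v/t_r)(\psi(0))$;
\item on $\psi(\D)$, we have $\sgn\Im t_p=\sgn(p-v)$ for every ancestor $p$ of $v$;
\item if $\xi=v$, then $t_s=t_r+2i$ at $\Phi(v)$, and $t_v$ maps a neighborhood $V_v\subseteq\psi(\D)$ of $\Phi(v)$ conformally onto the disk $D(2,\epsilon_1)$.
\end{enumerate}
\end{theorem}

\subsection{Positive intervals}
Fix a Markoff map.
A Farey interval $(r,s)$ is {\em positive} if $\bar t_rt_s$ lies in the open first quadrant, and {\em non-negative} if it lies in the closed first quadrant.
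Its {\em flux} is $F(r,s)=\Im(\bar t_rt_s)$.
These notions are preserved if we reverse the order of the slopes and conjugate the traces.
This is the symmetry we refer to below.

The traces of consecutive neighbors of $p$ satisfy $y_{j+1}+y_{j-1}=t_py_j$.
Multiplying by $\bar y_j$, taking imaginary parts and summing, we obtain
\begin{equation}\label{eq:green}
\begin{aligned}
F(p_n^-,p_{n+1}^-)+F(I_p)&=\Im t_p\cdot\textstyle\sum_{j=0}^n|t_{p_j^-}|^2,\\
F(p_{n+1}^+,p_n^+)+F(I_p)&=-\Im t_p\cdot\textstyle\sum_{j=0}^n|t_{p_j^+}|^2 .
\end{aligned}
\end{equation}
This yields a {\em sign rule}: if $I_p$ and a left (respectively right) cell of $p$ have non-negative fluxes, not both zero, then $\Im t_p>0$ (respectively $\Im t_p<0$).

\begin{lem}\label{lem:right}
Let $I_v=(r,s)$ be a child of a non-negative interval, and let $w$ be the endpoint of that interval different from $r,s$.
Suppose that $t_w\neq0$ and $\bar t_rt_s\in i\R_{>0}$.
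Then neither child of $I_v$ is positive.
If one of them is non-negative and $t_v\neq0$, then the Markoff map has real type.
\end{lem}
\begin{proof}
By symmetry, assume that the parent is $(r,w)$.
Then $t_w/t_r$ is non-zero and lies in the closed first quadrant.
By \eqref{eq:markoff}, its product with $t_v/t_r$ is $1+(t_s/t_r)^2\in\R$.
So $t_v/t_r$ lies in the closed second or fourth quadrant.

Since $t_s/t_r\in i\R_{>0}$, a positive (respectively non-negative) child forces $t_v/t_r$ into the open (respectively closed) first quadrant.
The former is impossible.
In the latter case $(t_v/t_r)^2$ and $(t_s/t_r)^2$ are real, and hence so is $t_r^2=(t_r^2+t_v^2+t_s^2)^2/(t_v^2t_s^2)$.
\end{proof}

Let $\cO\subseteq\cX$ be the open set of triples $(t_r,t_v,t_s)$ for which
$$
(r,s)\text{ is positive},\qquad F(v^-,v)>0,\qquad F(v,v^+)>0,
$$
where $t_{v^-}=t_rt_v-t_s$ and $t_{v^+}=t_vt_s-t_r$.
For rational $v>1$, define the open set
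$$
\cD_v=\{\mu\in\C: T_v(\mu)\in\cO\text{ and every Farey interval }J\supseteq I_v\text{ is positive}\}.
$$
Note that $(n,\infty)$ is positive if and only if $\Im\mu>0$ and $\Re\mu>2n$.
By the sign rule,
\begin{equation}\label{eq:sign}
\sgn\Im t_p=\sgn(p-v)\quad\text{on $\cD_v$, for every ancestor $p$ of $v$.}
\end{equation}

\begin{lem}\label{lem:closed}
If $T_v(\mu)\in\cO$ and every Farey interval $J\supseteq I_v$ is non-negative at $\mu$, then $\mu\in\cD_v$.
In particular, $T_v(\cD_v)$ is closed in $\cO$.
\end{lem}
\begin{proof}
Otherwise, let $J=(a,b)\supsetneq I_v$ be the smallest of these intervals that is not positive.
If $(1,\infty)$ is positive then so is $(0,\infty)$.
Hence $J\neq(0,\infty)$, and $a\geq1$.

The cell of $a$ at $v$ has positive flux, by the minimality of $J$ and the definition of $\cO$.
So $\Im t_a<0$ by the sign rule.
Likewise $\Im t_b>0$, unless $b=\infty$ and $t_b=2$.
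Thus $\bar t_at_b$ is neither zero nor a positive real number, and therefore $\bar t_at_b\in i\R_{>0}$.

Let $w$ be the endpoint of the parent of $J$ different from $a,b$.
We check that $t_w\neq0$.
If $w\neq0,\infty$, then $J$ is a cell of $w$ with positive flux, and the sign rule applies.
If $w=0$, then $a=1$ and $\Im t_0=\Im t_1-2<0$.
If $w=\infty$, then $t_w=2$.
By Lemma \ref{lem:right}, no child of $J$ is positive, contrary to minimality.
\end{proof}

\subsection{Positivity on the boundary of the slice}
We next show that these sets contain the boundary arcs we are interested in.

\begin{lem}\label{lem:ray}
For every rational $u>1$, we have $\Phi(u)\in\cD_u$.
\end{lem}
\begin{proof}
Along the pleating ray of $u$, formula \eqref{eq:top} gives
$$
\arg t_p=\big(2q(p-u)+o(1)\big)/\Im\mu\qquad(\Im\mu\to\infty)
$$
for each finite slope $p$ with denominator $q$.
So the far end of the ray lies in $\cD_u$.
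Let $\mu$ be a point of the closed ray that lies in $\overline{\cD_u}$.
By connectedness and Lemma \ref{lem:closed}, it suffices to show that $T_u(\mu)\in\cO$.

Write $I_u=(r,s)$.
At $\mu$ we have $t_u\geq2$, and $\Im t_r\leq0\leq\Im t_s$ by \eqref{eq:sign}.
By Lemma \ref{lem:real}, $t_r$ and $t_s$ are non-zero and not both real.
Hence
$$
F(u^-,u)=t_u(\Im t_s-t_u\Im t_r)>0,\qquad F(u,u^+)=t_u(t_u\Im t_s-\Im t_r)>0,
$$
and $\bar t_rt_s\notin\R_{\geq0}$.
If $\bar t_rt_s\in i\R_{>0}$, then $\Re t_r\geq0$.
So $(r,u)$ is non-negative, and Lemma \ref{lem:right} contradicts Lemma \ref{lem:real}.
Thus $(r,s)$ is positive.
\end{proof}

Approximating $\xi$ by rationals and using \eqref{eq:sign}, we obtain the following.

\begin{cor}\label{cor:weak}
Let $\xi>1$ be real.
At $\Phi(\xi)$, every Farey interval whose closure contains $\xi$ is non-negative.
If $\xi\in\overline{I_p}$, then $\Im t_p\geq0$ when $p\geq\xi$, and $\Im t_p\leq0$ when $p\leq\xi$.
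\end{cor}

Let $\cK$ be the closure of $\bigcup_{v>1}T_v(\Phi([v^-,v^+]))$.
By \eqref{eq:renorm} and Theorem \ref{thm:ELT}, it is a compact subset of $\cX$, and its points represent groups $Q(\sigma,\tau)$ with $\sigma\in[-\infty,0]$ and $\tau\in[\frac12,2]$.

\begin{lem}\label{lem:compact}
We have $\cK\subseteq\cO$.
Consequently $\Phi([v^-,v^+])\subseteq\cD_v$ for every rational $v>1$.
\end{lem}
\begin{proof}
Consider a point $(t_r,t_v,t_s)$ of $\cK$.
By symmetry, assume it is a limit of triples with $\xi\in[v^-,v]$.
We keep the same names for the slopes in the limit.
By Corollary \ref{cor:weak}, after passing to a subsequence, the parent of $(r,s)$ and the intervals $(r,s)$, $(r,v)$, $(v^-,v)$ are non-negative, and
$$
\Im t_r,\ \Im t_{v^-}\leq0\leq\Im t_v,\ \Im t_s .
$$
Lemma \ref{lem:real} applies to the limit.
In particular, if one of the last three intervals has zero flux, then the traces at its endpoints are real and have the same sign.

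If $F(r,s)=0$, then $F(r,v)=t_r\Im t_v$ and $F(v^-,v)=-t_s\Im t_v$.
Both are non-negative, so $t_v$ is real and we have real type.
Thus $F(r,s)>0$, and Lemma \ref{lem:right} shows that $(r,s)$ is positive.

Next, $F(v,v^+)=|t_v|^2\Im t_s+F(r,v)$.
This is positive, for otherwise $t_r,t_v,t_s$ would all be real.

Finally, suppose $F(v^-,v)=0$.
Then $F(r,v^-)=(t_{v^-}/t_v)F(r,v)\geq0$.
As $t_v$ is real, \eqref{eq:green} gives $F(r,v^-)+F(r,s)=0$, which contradicts $F(r,s)>0$.

So $\cK\subseteq\cO$.
The second assertion follows from Corollary \ref{cor:weak} and Lemma \ref{lem:closed}.
\end{proof}

\subsection{An invariant cone}
Let $a_p=t_p'/t_p$, where the derivative is taken with respect to $\mu$.
For $I_v=(r,s)$, let $\kappa_v=t_s^2/(t_r^2+t_s^2)$.
If $I_v$ is positive, then $\Im\kappa_v>0$.

\begin{lem}\label{lem:cone}
On $\cD_v$, we have $a_s\neq a_r$ and
$$
\Im\frac{a_v-a_r}{a_s-a_r}>2\Im\kappa_v .
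$$
\end{lem}
\begin{proof}
The function $H(a,b,c)=\Im\big((b-a)\overline{(c-a)}\big)$ is alternating in its three arguments.
Put $H_v=H(a_r,a_v,a_s)$.
Let $I_p$ be the parent of $I_v$, and let $w$ be as in Lemma \ref{lem:right}.
In increasing order, the Farey triangle of $p$ is $(r,s,w)$ or $(w,r,s)$.
So $H_p=-H(a_r,a_w,a_s)$.
Differentiating $t_vt_w=t_r^2+t_s^2$ gives $a_v+a_w-2a_r=2\kappa_v(a_s-a_r)$, whence
$$
H_v=H_p+2|a_s-a_r|^2\Im\kappa_v .
$$
The same identity holds for every ancestor of $v$ other than $1$, and none of the traces involved vanishes on $\cD_v$.
Since $a_0=1/\mu$, $a_1=1/(\mu-2)$ and $a_\infty=0$, we have
$$
H_1=\frac{2\Im\mu}{|\mu(\mu-2)|^2}>0 .
$$
By induction $H_p>0$, so $H_v>2|a_s-a_r|^2\Im\kappa_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chart}]
The functions $x=\log(t_v/t_r)$ and $y=\log(t_s/t_r)$ are local coordinates on $\cO$, since $t_r=(1+e^{2x}+e^{2y})e^{-x-y}$.
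By Lemma \ref{lem:cone}, the curve $T_v(\cD_v)$ is locally a graph $y=y(x)$, with
\begin{equation}\label{eq:slope}
\Im\frac{dy}{dx}\leq0,\qquad \Big|\frac{dy}{dx}\Big|\leq\frac1{2\Im\kappa_v}.
\end{equation}
By Lemma \ref{lem:compact}, we may choose a compact neighborhood $\cK'\subseteq\cO$ of $\cK$.
On $\cK'$ the slope is at most a constant $M$ independent of $v$.
Choose $\epsilon_0$ so that the closed bidisk of radii $(\epsilon_0,M\epsilon_0)$ about each point of $\cK$ lies in $\cK'$.

Start at $T_v(\Phi(\xi))\in\cK\cap T_v(\cD_v)$, and continue the graph over growing disks of radius less than $\epsilon_0$.
It is $M$-Lipschitz, so it stays in the bidisk and extends to each closed disk.
By Lemma \ref{lem:closed} the extension still lies in $T_v(\cD_v)$, so the continuation can go on.
We obtain a graph over the disk of radius $\epsilon_0$, and its preimage under $T_v$ defines $\psi$.
This proves (1), and (2) follows from \eqref{eq:sign}.

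Now let $\xi=v$.
At $\Phi(v)$ we have $t_v=2$, so $(t_s-t_r)^2=-4$.
Corollary \ref{cor:weak} gives $t_s=t_r+2i$, and then $2\Re t_s=F(r,s)>0$.
At any point of $\cK$ with $t_v=2$ and $t_s=t_r+2i$, the kernel of $dt_v$ on the tangent plane of $\cX$ is the line $dt_r=dt_s$.
On this line $dy/dx=2i/t_s$, which has positive imaginary part.
So $dt_v$ is non-zero on every direction satisfying \eqref{eq:slope}.
By compactness, $|(t_v\circ\psi)'(0)|$ is bounded below independently of $v$.
As the functions $t_v\circ\psi$ are uniformly bounded, (3) follows.
\end{proof}

\section{The welding homeomorphism of the Maskit slice}\label{sec:weld}
Here we prove Theorem \ref{thm:C}.
Write $\|A\|$ for the length of $h(A)$, and set
$$
\ell_n^-(p)=\|(p_n^-,p)\|,\qquad \ell_n^+(p)=\|(p,p_n^+)\| .
$$
The constants implicit in $\asymp$ and $\lesssim$ never depend on the slopes.
Recall that the modulus of the family of curves in $\Low$ joining disjoint intervals $A,B\subseteq\R$ is bounded above in terms of $\dist(A,B)/\min(|A|,|B|)$, and tends to $0$ as this ratio tends to infinity.

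\subsection{Estimates at the cusps}
Near each cusp, $\cE$ is comparable to a half-strip.

\begin{lem}\label{lem:strip}
There are constants $C>1$ and $R>C+1$ so that for each rational $p>1$ there is a conformal embedding $\chi$ of $P=\{\Re\omega>R\}$ into $\C$ with the following properties.
\begin{enumerate}
\item $P\cap\{|\Im\omega|<1/C\}\subseteq\chi^{-1}(\cE)\subseteq\{|\Im\omega|\leq C\}$.
\item If $\xi\in\R$ and $\Phi(\xi)=\chi(\omega)$, then $\big|\Re\omega-|\eta_p(\xi)|\big|\leq C$, and $\Im\omega$ has the sign of $\eta_p(\xi)$.
\item If $\xi\in\R-\{p\}$ and $|\eta_p(\xi)|>R+C$, then $\Phi(\xi)\in\chi(P)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $R$ large, Theorem \ref{thm:chart}(3) allows us to define $\chi(\omega)$ as the point of $V_p$ at which $t_p=2\cos(\pi/\omega)$.
If $\chi(\omega)=\Phi(\tau)$, then $\omega_p=\pm\omega$.
By Theorem \ref{thm:pivot} and \eqref{eq:eta}, $\omega_p$ is at bounded hyperbolic distance from $\eta_p(\tau)+i$.
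Thus $\Im\omega_p\geq1/C$, and $|\omega_p-\eta_p(\tau)|\leq C$ if $\tau$ is real, for a universal $C$.
This gives (2) and the first inclusion in (1).

Let $N=\{\tau\in\Hyp\cup\R:|\eta_p(\tau)|\geq R_1\}$, a connected set containing $p$.
If $R_1$ is large, the same estimates hold on $N-\{p\}$, and $t_p(\Phi(N))\subseteq D(2,\epsilon_1)$.
Since $V_p$ is a component of $t_p^{-1}(D(2,\epsilon_1))$, we get
\begin{equation}\label{eq:horo}
\Phi(N)\subseteq V_p .
\end{equation}
This gives (3) when $R>R_1$.
The map $\tau\mapsto\omega_p\in\C$ is proper on $N-\{p\}$ and open on its interior.
After increasing $C$, it sends the boundary into $\{\Im\omega\leq C\}\cup\{|\omega|\leq CR_1\}$.
Its image meets the connected set $\{\Im\omega>C,\ |\omega|>CR_1\}$, and therefore contains it.
Taking $R>CR_1$ gives the second inclusion in (1).
\end{proof}

\begin{lem}\label{lem:cusp}
There are integers $n_0,L\geq2$ so that for all rational $p>1$ and all $m,n\geq n_0$,
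\begin{enumerate}
\item $\ell_n^-(p)\asymp\ell_m^+(p)$ if $|m-n|\leq1$, uniformly in $m$ and $n$;
\item $\ell_{n+L}^\pm(p)\leq\frac12\ell_n^\pm(p)$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $n_0>R+C+3$, and use $\omega$ as a coordinate on $\chi(P)$.

(1) Let $a=\ell_n^-(p)$ and $b=\ell_m^+(p)$.
The semicircles in $\Low$ centered at $h(p)$ with radius between $a$ and $b$ form a family of modulus $|\log(b/a)|/\pi$.
Each of them is mapped by $\Psi$ to a crosscut of $\cE$.
By \eqref{eq:eta} and Lemma \ref{lem:strip}, one endpoint of the crosscut satisfies $\Re\omega\geq n-C$.
The other endpoint either lies outside $\chi(P)$, or satisfies $\Re\omega\leq n+C+2$ and lies on the opposite side of the strip $|\Im\omega|<1/C$.

Consider the rectangle $\{|\Re\omega-n|\leq C+3,\ |\Im\omega|\leq C\}$.
If the crosscut is contained in it, then it has length at least $2/C$.
If not, it crosses a vertical band of width $1$ at one end of the rectangle.
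The Euclidean metric on the rectangle therefore bounds the modulus by a constant.

(2) For $n+C+1<x<n+L-C$, take the component of $\chi^{-1}(\cE)\cap\{\Re\omega=x\}$ that contains $x$.
It is a crosscut of length at most $2C$, and it joins $\Phi((p_n^-,p_{n+L}^-))$ to $\Phi((p_{n+L}^+,p_n^+))$.
So the curves in $\Low$ joining $h((p_n^-,p_{n+L}^-))$ to $(h(p),\infty)$ have modulus at least $(L-2C-1)/2C$.
For $L$ large, this forces $\ell^-_{n+L}(p)\leq\|(p_n^-,p_{n+L}^-)\|$.
The right side is treated in the same way.
\end{proof}

\subsection{Estimates between the cusps}
The next lemma is proved by compactness.
The main point is that no other part of the slice comes close to a given boundary arc from the outside.

\begin{lem}\label{lem:middle}
Let $A_0,B_0$ be non-degenerate compact intervals, both in $(\frac12,1)$ or both in $(1,2)$.
Then $\|g_v^{-1}(A_0)\|\asymp\|g_v^{-1}(B_0)\|$ for all rational $v>1$, with constants depending only on $A_0$ and $B_0$.
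\end{lem}
\begin{proof}
By symmetry we consider $(\frac12,1)$.
Suppose the ratio tends to $0$ or $\infty$ along a sequence $v_k$, and set
$$
\Phi_k=\Phi\circ g_{v_k}^{-1},\qquad h_k=h\circ g_{v_k}^{-1},\qquad\Theta_k=T_{v_k}\circ\Phi_k .
$$
Pass to a subsequence so that $g_{v_k}(\infty)\to\sigma\in[-\infty,0]$.
By \eqref{eq:renorm} and Theorem \ref{thm:ELT}, we may also assume that $\Theta_k$ converges locally uniformly on $\Hyp\cup(0,\infty)$ to a lift $\Theta$ of $Q(\sigma,\cdot)$.
This lift is injective.
We will show that each $x\in(\frac12,1)$ has a neighborhood in which any two non-degenerate compact intervals have $h_k$-images of comparable length as $k\to\infty$.
A finite chain of such neighborhoods then gives a contradiction.

Let $\psi_k$ be the chart of Theorem \ref{thm:chart} for $v_k$, centered at $\Phi_k(x)$.
Its image is a component of the preimage of a disk under $t_v/t_r$, and $\psi_k^{-1}$ is expressed through this ratio.
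So for a small closed half-disk $N\subseteq\Hyp\cup(\frac12,1)$ centered at $x$ and all large $k$, the maps
$$
\phi_k=\psi_k^{-1}\circ\Phi_k:N\longrightarrow\tfrac12\D
$$
are defined, and they converge uniformly to a map $\phi$.
The maps $T_{v_k}\circ\psi_k$ are uniformly Lipschitz on $\frac12\D$ and $\Theta$ is injective, so $\phi$ is injective.

We claim that there is $\delta>0$ so that for all large $k$,
\begin{equation}\label{eq:clean}
\delta\D\cap\psi_k^{-1}(\cE)=\delta\D-\phi_k(N).
\end{equation}
\begin{proof}[Proof of the claim]
At $\Theta(x)$, the point $x$ lies in the closure of a left cell of $v$ and in the closure of a right cell of $v^-$, and these cells are non-negative.
Since $F(r,s)>0$ by Lemma \ref{lem:compact}, the sign rule gives $\Im t_v>0$.
As $\Im t_r\leq0$ and $(r,v)$ is non-negative, it follows that $F(r,v)>0$.
The sign rule now gives $\Im t_{v^-}<0$.

Suppose that $\Phi(\xi_k)=\psi_k(z_k)$ with $\xi_k\in\R$ and $z_k\to0$ along a subsequence.
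Then $T_{v_k}(\Phi(\xi_k))\to\Theta(x)$.
So for large $k$ these two strict signs hold at $\Phi(\xi_k)$, along with those of Theorem \ref{thm:chart}(2).
Corollary \ref{cor:weak} with $p=2$ and periodicity show that $\Re\Phi\leq2$ on $(-\infty,1]$.
As $\Im t_1<0$ at $\Phi(\xi_k)$, we have $\xi_k>1$.
By Corollary \ref{cor:weak} again, if $\xi_k\in I_p$, then a strict sign of $\Im t_p$ determines which child of $I_p$ contains $\xi_k$.
Descending the Farey tree, we find $\xi_k\in(v_k^-,v_k)$.
The injectivity of $\Theta$ on $[\frac12,1]$ then gives $g_{v_k}(\xi_k)\to x$.

Hence $\delta\D\cap\psi_k^{-1}(\partial\cM)\subseteq\phi_k(N)$ for some $\delta$ and all large $k$.
Shrink $\delta$ so that $\delta\D$ also misses the $\phi_k$-image of the semicircular side of $N$.
Since $\Phi$ is a homeomorphism, the set $\big(\delta\D\cap\psi_k^{-1}(\overline\cM)\big)-\phi_k(N)$ is closed in $\delta\D$.
It is also open, as it contains no point of $\psi_k^{-1}(\partial\cM)$.
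It omits $0$, so it is empty.
\end{proof}

By the Schoenflies theorem, there is an open interval $N'\subseteq N$ about $x$ so that any two points of $\phi(N')$ are joined by an arc in $\delta\D$ that meets $\phi(N)$ only at its ends.
Let $A,B\subseteq N'$ be disjoint non-degenerate compact intervals, and join an interior point of $\phi(A)$ to an interior point of $\phi(B)$ by such an arc.
Take small disks $D_A,D_B$ about its ends, with disjoint closures that meet $\phi(\partial N)$ only in the interiors of the arcs $\phi(A)$ and $\phi(B)$ respectively.
Let $G\subseteq\delta\D$ be a domain formed by these disks and a thin neighborhood of the arc, so that the closure of $G-(D_A\cup D_B)$ misses $\phi(N)$.

For large $k$, the same properties hold with $\phi_k$ in place of $\phi$.
Moreover, $\phi_k(A)\cap D_A$ and $\phi_k(B)\cap D_B$ contain arcs of definite diameter in a fixed compact subset of $G$.
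The curves in $G$ joining these arcs have modulus bounded below.
Each of them has a subarc that joins $\phi_k(A)$ to $\phi_k(B)$ outside $\phi_k(N)$.
By \eqref{eq:clean}, the curves in $\Low$ joining $h_k(A)$ to $h_k(B)$ have modulus bounded below, so
$$
\dist(h_k(A),h_k(B))\lesssim\min(|h_k(A)|,|h_k(B)|).
$$
Thus $|h_k(A')|\lesssim|h_k(A)|$ for every compact interval $A'\subseteq N'$ adjacent to $A$.
Any compact interval in $N'$ is covered by $A$ and two such intervals, which gives the required comparison.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The map $h\circ\qm^{-1}$ commutes with $x\mapsto x+1$.
So it is quasisymmetric provided that adjacent dyadic intervals of equal length at most $1$ have images of comparable length.
In other words, we must show for all $n\geq0$ that
\begin{equation}\label{eq:goal}
\ell_n^-(p)\asymp\ell_n^+(p)\ \text{ if }p\notin\Z,\qquad \ell_n^-(p)\asymp\ell_{n+1}^+(p)\ \text{ if }p\in\Z,
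\end{equation}
and we may assume $2<p\leq3$.
The case $p=3$ follows from Lemma \ref{lem:cusp}(1).

For any rational $v>2$, apply Lemma \ref{lem:cusp}(2) with $n=n_0$ at both endpoints of $(v^-,v)=g_v^{-1}((\frac12,1))$.
It bounds the $h$-length of an end segment by that of an adjacent interval, whose image under $g_v$ is a fixed compact subinterval of $(\frac12,1)$.
By Lemma \ref{lem:middle}, it follows that $\ell_1^-(v)\asymp\|g_v^{-1}(A)\|$ for each fixed non-degenerate compact interval $A\subseteq(\frac12,1)$.
In particular $\ell_1^-(v)\asymp\ell_{n_0}^-(v)$, and in the same way $\ell_1^+(v)\asymp\ell_{n_0}^+(v)$.
Together with Lemma \ref{lem:cusp}(1), this gives
\begin{equation}\label{eq:n1}
\ell_n^-(v)\asymp\ell_n^+(v)\qquad\text{for all }n\geq1 .
\end{equation}

It remains to treat $n=0$ for $2<p<3$.
Write $I_p=(r,s)$, so that $p=r_m^+$ for some $m\geq1$.
For $j\geq m$, let $c_j=\|(r_{j+1}^+,r_j^+)\|=\ell_1^-(r_j^+)$.
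By \eqref{eq:n1}, $c_{j+1}\asymp\ell_1^+(r_{j+1}^+)\leq c_j$.
By Lemma \ref{lem:cusp}(2),
$$
\ell_0^-(p)=\ell_m^+(r)\leq2\sum_{j=m}^{m+n_0+L-1}c_j\lesssim c_m=\ell_1^-(p).
$$
Similarly $\ell_0^+(p)\lesssim\ell_1^+(p)$.
So \eqref{eq:goal} for $n=0$ follows from \eqref{eq:n1}.
\end{proof}

\section{Quasiconformal equivalence with the cauliflower}\label{sec:qc}
This section contains the proofs of Theorems \ref{thm:B} and \ref{thm:A}.
Identify the unit circle with $\R/\Z$, on which $\qm$ acts.
For a bounded Jordan domain $\Omega$, choose conformal maps $\Phi_\Omega:\D\longrightarrow\Omega$ and $\Psi_\Omega:\hat\C-\overline\D\longrightarrow\hat\C-\overline\Omega$ with $\Psi_\Omega(\infty)=\infty$.
The welding of $\Omega$ is $h_\Omega=\Psi_\Omega^{-1}\circ\Phi_\Omega$.

\begin{prop}\label{prop:crit}
Suppose that $h_\Omega=q_1\circ\qm\circ q_2$, where $q_1,q_2$ are orientation-preserving quasisymmetric maps.
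Then some quasiconformal homeomorphism of $\C$ maps $\Omega$ onto the cauliflower and sends $\Phi_\Omega(x)$ to the landing point of the external ray of angle $\qm(q_2(x))$, for every $x\in\R/\Z$.
\end{prop}
\begin{proof}
Let $\Phi_c,\Psi_c,h_c$ be the corresponding maps for the cauliflower, normalized so that the angle $0$ corresponds to the parabolic point on both sides.
We use two known facts.
\begin{itemize}
\item The map $k=h_c^{-1}\circ\qm$ is quasisymmetric \cite{McM25}.
It conjugates the Farey map of $\R/\Z$ to a parabolic Blaschke product of degree $2$, matching their parabolic points, so this is also a case of the extension theorem for circle conjugacies in \cite[\S4]{LMMN25}.
\item A homeomorphism of $\hat\C$ that is quasiconformal off $J(z^2+1/4)$ is quasiconformal.
Indeed, the cauliflower is a John domain \cite{CJY94}, and boundaries of John domains are removable \cite{Jon95}.
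\end{itemize}
Extend $k\circ q_2$ quasiconformally to $\D$, and extend $q_1^{-1}$ quasiconformally to $\hat\C-\overline\D$ fixing $\infty$.
The maps $\Phi_c\circ k\circ q_2\circ\Phi_\Omega^{-1}$ on $\overline\Omega$ and $\Psi_c\circ q_1^{-1}\circ\Psi_\Omega^{-1}$ on $\hat\C-\Omega$ both equal $\Psi_c\circ\qm\circ q_2\circ\Phi_\Omega^{-1}$ on $\partial\Omega$.
Together they define a homeomorphism whose inverse is quasiconformal off the Julia set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The welding of $\cM^*$ is the map induced by $h$ on $\R/\Z$.
By Theorem \ref{thm:C}, Proposition \ref{prop:crit} applies with $q_2=\mathrm{id}$.
\end{proof}

\subsection{A holomorphic motion of the boundary}
We now exchange the roles of the two ends.
Points of $\cX$ are written as $(t_0,t_1,t_\infty)$.
The line
$$
\Lambda=\{(x,2,x+2i):x\in\C\}\subseteq\cX
$$
projects injectively to $\cX/\pm$.
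By equivariance and conjugation, its point with $x=i\,\overline{\Phi(\eta(\bar\sigma))}$ represents $Q(\sigma,1)$.
So the groups $Q(\sigma,1)$, $\sigma\in\Low$, form a mirror image of $\cM$ in $\Lambda$, parametrized conformally by $\sigma$.

For each rational $u<0$, there is $v\in(1,2)$ with $g_v(\infty)=u$.
Let $L_u=T_v(V_v)$.
By Theorem \ref{thm:chart}(3), this is a disk parametrized by $c=t_1\in D(2,\epsilon_1)$, and it meets $\Lambda$ at $Q(u,1)$.
All of these disks lie in $\cK'$.
After decreasing $\epsilon_1$, they therefore lie in a neighborhood of $\Lambda\cap\cK'$ on which $(c,x)=(t_1,t_0)$ are coordinates.
Write $L_u$ as a graph $x=x_u(c)$.

\begin{lem}\label{lem:disjoint}
The disks $L_u$ are pairwise disjoint.
\end{lem}
\begin{proof}
Subdivide $(-\infty,0)$ by mediants until $u$ is reached.
The mediants $p$ that occur are $u$ itself and images under $g_v$ of ancestors of $v$.
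By Theorem \ref{thm:chart}(2), and since $t_u=2$, each of them satisfies $\sgn\Im t_p=\sgn(u-p)$ on $L_u$.
If $u<u'$, the first mediant $p$ that falls in $[u,u']$ occurs for both $u$ and $u'$.
Then $\Im t_p$ has different signs on $L_u$ and $L_{u'}$.
\end{proof}

Thus the points $x_u(c)$ move holomorphically.
By the $\lambda$-lemma, we obtain pairwise disjoint graphs $L_\xi=\{x=x_\xi(c)\}$ for all real $\xi<0$, depending continuously on $\xi$.
By \eqref{eq:horo}, applied with $\epsilon_1/2$, and by continuity, there is $R_2$ so that
\begin{equation}\label{eq:leaf}
Q(\xi,\tau)\text{ is represented by a point of }L_\xi\quad\text{if }\xi<0\text{ and }\Im\eta(\tau)>R_2 .
\end{equation}

\subsection{Bers slices}
The projective structures with parabolic cusp on marked punctured tori form a holomorphic affine line bundle over $\Hyp$, which we trivialize as $\Hyp\times\C$.
The holonomy map from $\Hyp\times\C$ to $\cX/\pm$ is locally biholomorphic \cite{Hej75,Luo93}.
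Let $(\tau,\beta^\tau(\sigma))$ be the structure that the quasifuchsian group $Q(\sigma,\tau)$ induces on the surface $\tau$.
Up to an affine map, $\beta^\tau:\Low\longrightarrow\C$ is the Bers embedding, and its image $B^\tau$ is the {\em Bers slice}.

By \cite[Theorem B]{Min99}, $\beta^\tau$ extends to a homeomorphism from $\overline\Low$ onto $\overline{B^\tau}$.
Since it depends holomorphically on $\tau$, the $\lambda$-lemma \cite{Slo91} shows that the extension is jointly continuous, and that $\beta^{\tau'}\circ(\beta^\tau)^{-1}$ extends to a quasiconformal homeomorphism of $\C$.

\begin{lem}\label{lem:transfer}
Let $\xi_0<0$ and $\Im\eta(\tau_0)>R_2$.
There is a quasiconformal homeomorphism from a neighborhood of $Q(\xi_0,1)$ in $\Lambda$ onto a neighborhood of $\beta^{\tau_0}(\xi_0)$ in $\C$ that sends $Q(\xi,1)$ to $\beta^{\tau_0}(\xi)$ for all real $\xi$ near $\xi_0$.
\end{lem}
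\begin{proof}
We use the standard interpolation between two transversals of a holomorphic motion (cf.\ \cite[Appendix 2]{Lyu99}).
Let $P_0\in L_{\xi_0}$ represent $Q(\xi_0,\tau_0)$, and let $c_0$ be its $c$-coordinate.
Near $P_0$, holonomy identifies $\cX$ with an open subset of $\Hyp\times\C$.
By \eqref{eq:leaf}, the leaves $L_\xi$ with $\xi$ near $\xi_0$ then become the graphs of the functions $\tau\mapsto\beta^\tau(\xi)$.
In particular, $L_{\xi_0}$ is transverse to the fiber $\Sigma=\{\tau=\tau_0\}$.

Replace the coordinate $x$ by $x-x_{\xi_0}(c)$, so that $L_{\xi_0}=\{x=0\}$.
Near $P_0$, the curve $\Sigma$ is a graph $c=c_0+\gamma(x)$ with $\gamma(0)=0$.
For $|\lambda|<2$, let $\Sigma_\lambda$ be the graph $c=c_0+\lambda\gamma(x)$ over a small disk.
If $\xi$ is close to $\xi_0$, Rouch\'e's theorem shows that $L_\xi$ meets each $\Sigma_\lambda$ exactly once.
The $x$-coordinate of this point is holomorphic in $\lambda$, and it is injective in $\xi$ since the leaves are disjoint.

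We thus have two holomorphic motions, one in $c$ from $\Lambda$ to $\Sigma_0$, and one in $\lambda$ from $\Sigma_0$ to $\Sigma$.
Extend both by \cite{Slo91} and compose the resulting quasiconformal maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The map $j(x)=x/(1+2|x|)$ is a bi-Lipschitz homeomorphism from $\hat\R$ to $\R/\Z$, given piecewise by elements of $\PSL_2(\Z)$.
Put $\hqm=\qm\circ j$.
An element of $\PSL_2(\Z)$ that maps one bounded interval between Farey neighbors onto another preserves mediants, so $\qm$ conjugates it there to an affine map.
Hence for each $g\in\PSL_2(\Z)$, the maps $\hqm\circ g\circ\hqm^{-1}$ and $\qm\circ g\circ\hqm^{-1}$ are locally piecewise linear wherever they are defined.

Let $h^\tau=\Psi_{B^\tau}^{-1}\circ\beta^\tau$ on $\hat\R$.
Call $(\tau,\xi)$ {\em regular} if $h^\tau\circ\hqm^{-1}$ is quasisymmetric near $\hqm(\xi)$.

Let $\tau_0,\xi_0$ be as in Lemma \ref{lem:transfer}.
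The map given by that lemma preserves orientation, and both slices are conformal images of $\Low$.
So it locally sends the exterior of one slice to the exterior of the other.
By reflection, the induced map between the exterior conformal parameters is locally quasisymmetric.
For the slice in $\Lambda$, this parameter is $h\circ\eta$, and
$$
h\circ\eta\circ\hqm^{-1}=(h\circ\qm^{-1})\circ(\qm\circ\eta\circ\hqm^{-1})
$$
is locally quasisymmetric by Theorem \ref{thm:C}.
So $(\tau_0,\xi_0)$ is regular.

Since $\beta^\tau\circ(\beta^{\tau_0})^{-1}$ extends quasiconformally to $\C$, every pair $(\tau,\xi)$ with $\xi<0$ is regular.
For $g\in\PSL_2(\Z)$, the maps $\beta^{g(\tau)}\circ g$ and $\beta^\tau$ differ by an affine map, so regularity is $\PSL_2(\Z)$-invariant.
The translates of $(-\infty,0)$ cover $\hat\R$.
Hence all pairs are regular, and $h^\tau=q\circ\qm\circ j$ with $q$ quasisymmetric.

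The boundary orientation of $\Low$ is opposite to that of $\hat\R$.
As $\qm(-x)=-\qm(x)$, we may reverse the orientation on both sides of $\qm$, and Proposition \ref{prop:crit} applies to $B^\tau$.
\end{proof}

\end{document}
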